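\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mbs}{\mathbb{S}}
\newcommand{\vr}{\varepsilon}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Scalar curvature and the critical level in the spinorial Yamabe problem on product manifolds}
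\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the spinorial Yamabe equation on a product $M_1\times M_2$ with the metric $\vr^{-2}g^{(1)}\oplus g^{(2)}$. Bartsch and Xu found one spike layer solution for small $\vr$. Its position maximizes a functional that involves the curvature tensor and an unknown ground state. Under the same hypotheses we construct spikes at every stable critical set of the scalar curvature of $M_1$, and we bound their number from below. The proof rests on a radial limit profile, which we show to be nondegenerate in all dimensions. In contrast with the scalar equation, positive curvature raises the energy of a spike. We also prove that the strict spinorial Aubin inequality is false in general. In each dimension $n\ge6$ there are products of a hyperbolic surface and a round sphere whose B\"ar--Hijazi--Lott invariant equals that of $S^n$ and is not attained.

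\medskip
\noindent{\bf MSC 2020:} Primary 53C27; Secondary 35B40, 35Q41, 58E30, 58J50.

\noindent{\bf Keywords.} Spinorial Yamabe equation; spike layer solutions; nondegeneracy; B\"ar--Hijazi--Lott invariant.
\end{abstract}

\section{Introduction}

On a closed spin manifold $(N,g,\sigma)$ of dimension $n\geq2$, with Dirac operator $D_g$, the spinorial Yamabe equation is
\begin{equation}\label{SY}
D_g\phi=|\phi|^{p-2}\phi,\qquad p=\frac{2n}{n-1}.
\end{equation}
It is conformally invariant, and the exponent $p$ is critical. Write $\lambda_1^+$ for the first positive Dirac eigenvalue and $\omega_n$ for the volume of the unit sphere $S^n$. The B\"ar--Hijazi--Lott invariant satisfies
\begin{equation}\label{Aubin}
\lambda^+_{\min}(N,[g],\sigma):=\inf_{\tilde g\in[g]}\lambda_1^+(\tilde g)\vol(N,\tilde g)^{1/n}\le \frac n2\,\omega_n^{1/n},
\end{equation}
see \cite{AGHM}. Ammann \cite{Am} proved that if \eqref{Aubin} is strict, then \eqref{SY} has a $C^1$ solution with $\int|\phi|^p=(\lambda_{\min}^+)^n$. Strictness is known in special cases \cite{AHM,IX}. Whether it holds for every manifold not conformal to the sphere is stated as an open problem in \cite{SX2,WX}.

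On products one can avoid this question by separating variables. Sire and Xu \cite{SX1} and Bartsch and Xu \cite{BX} consider $N=M_1\times M_2$ with $g_\vr=\vr^{-2}g^{(1)}\oplus g^{(2)}$ and $m_i=\dim M_i$, under the hypothesis
\begin{itemize}
\item[$(H)$] $M_2$ has a Dirac eigenspinor $\varphi_\lambda$ of constant length one, with eigenvalue $\lambda\ne0$.
\end{itemize}
Suppose that $m_1$ is even or that both dimensions are odd, and write $(M,g)=(M_1,g^{(1)})$, $m=m_1$. For $\phi=\psi\otimes\varphi_\lambda$, and after normalizing $|\lambda|=1$, equation \eqref{SY} becomes
\begin{equation}\label{red}
\vr D\psi+\omega\psi=|\psi|^{p-2}\psi\quad\text{on }M.
\end{equation}
Here $\psi$ is a section of a graded Dirac bundle $\mbs^+\oplus\mbs^-$, and $\omega=\pm1$ on $\mbs^\pm$ (see Section \ref{sec2}). The limit equation as $\vr\to0$ is
\begin{equation}\label{lim}
D\psi+\omega\psi=|\psi|^{p-2}\psi\quad\text{on }\R^m.
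\end{equation}
Throughout, $\ip{\cdot}{\cdot}$ is the real part of the Hermitian product. The energy of \eqref{red} is
\[
\cL_\vr(\psi)=\vr^{-m}\int_M\Big(\frac12\ip{\vr D\psi+\omega\psi}{\psi}-\frac1p|\psi|^p\Big)d\vol_g .
\]

The main theorem of Bartsch and Xu \cite[Theorem 1.3]{BX} gives, for $m\ge2$ and small $\vr$, one solution of \eqref{red} with a single spike. Along a subsequence its position and profile converge to a maximizer $(y,\psi)$ of
\begin{equation}\label{Theta}
\Theta(y,\psi)=\frac1{12n}\int_{\R^m}\Ric_y(x,x)|\psi|^p+\frac1{12}\sum_{i,j}\int_{\R^m}\mathcal R_y(e_i,x,x,e_j)\ip{\partial_j\psi}{e_i\cdot\psi},
\end{equation}
where $\mathcal R$ is the curvature tensor and $\psi$ ranges over the centered ground states of \eqref{lim}. These ground states are not known, so the theorem does not locate the spike in terms of the metric alone.

This paper has two aims. The first is to construct spikes whose position is governed by the scalar curvature. The second is to decide whether \eqref{Aubin} is always strict away from the sphere. That would give solutions of \eqref{SY} on all products, with no hypothesis $(H)$ and no small parameter. We show that it is false, even for products that satisfy $(H)$.

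\subsection{An illustrative example}

Let $N=\Sigma\times S^1$, where $\Sigma$ is a closed surface with Gaussian curvature $K$. For small $\vr$, Theorem \ref{main} below gives a spike near a minimum point of $K$, a spike near a maximum point, and a spike near each nondegenerate saddle point. If $\Sigma$ is not a sphere, there are at least three solutions up to phase, whatever the metric. A spike at $y$ has energy
\[
E_*+2c_*K(y)\,\vr^2+O(\vr^3),\qquad c_*>0 .
\]
So among these spikes the energy is lowest at the \emph{minimum} of $K$.

The opposite was predicted for radial profiles in \cite[Remark 1.2]{BX}, on the ground that the second term of \eqref{Theta} vanishes for them. In fact that term does not vanish. It has the opposite sign to the first term and outweighs it; see Remark \ref{signrem}.

\subsection{Full statement of the results}

We begin with the limit profile. For $x\in\R^m$ put $r=|x|$ and $\hat x=x/r$.

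\begin{Thm}\label{profile}
Let $m\ge2$ and $n\ge m+1$. There are functions $u,v>0$ on $(0,\infty)$ such that, for every unit spinor $\xi\in\mbs^+$,
\[
U_\xi(x)=v(r)\,\xi-u(r)\,\hat x\cdot\xi
\]
is a smooth solution of \eqref{lim} with the following properties.
\begin{itemize}
\item[$(1)$] $|U_\xi|$ is positive and strictly decreasing in $r$, and $|U_\xi|=e^{-(1+o(1))r}$ as $r\to\infty$.
\item[$(2)$] The kernel in $H^1$ of the linearization of \eqref{lim} at $U_\xi$ is spanned over $\R$ by $\partial_1U_\xi,\dots,\partial_mU_\xi$ and the spinors $U_{\xi'}$ with $\xi'\in\mbs^+$, $\ip{\xi}{\xi'}=0$.
\item[$(3)$] $\Theta(y,U_\xi)=-c_*\Scal(y)$ for a constant $c_*=c_*(m,n)>0$.
\end{itemize}
\end{Thm}

Put $E_*=\frac1{2n}\int|U_\xi|^p$. Let ${\rm cl}(M)$ be the largest number of cohomology classes of positive degree, over some field, whose product is nonzero. Our main result is the following.

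\begin{Thm}\label{main}
Let $M=M_1$ be connected with $m\ge2$, let $M_2$ satisfy $(H)$, and let $m$ be even if $n$ is odd. For all small $\vr>0$, equation \eqref{red} has at least
\[
{\rm cl}(M)+2^{[(m-1)/2]}
\]
solutions, no two of which differ by a constant phase. Each of them, say $\psi_\vr$, has a center $y_\vr\in M$ and a unit spinor $\xi_\vr\in\mbs^+_{y_\vr}$ such that:
\begin{itemize}
\item[$(1)$] $|\psi_\vr|\le C_\gamma\exp\big(-\gamma\dist(\cdot,y_\vr)/\vr\big)$ on $M$, for every $\gamma<1$;
\item[$(2)$] $\psi_\vr(\exp_{y_\vr}(\vr x))-U_{\xi_\vr}(x)\to0$ uniformly for $|x|\le r_0/\vr$, where $r_0>0$ is fixed;
\item[$(3)$] $|\nabla\Scal(y_\vr)|\le C\vr$, and $\cL_\vr(\psi_\vr)=E_*+c_*\Scal(y_\vr)\,\vr^2+O(\vr^3)$.
\end{itemize}
Moreover, let $O\subset M$ be open and nonempty, and suppose that one of the following holds:
\begin{itemize}
\item[$(a)$] $\inf_O\Scal<\inf_{\partial O}\Scal$;
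\item[$(b)$] $\sup_O\Scal>\sup_{\partial O}\Scal$;
\item[$(c)$] $\nabla\Scal$ has no zero on $\partial O$ and has nonzero total index in $O$.
\end{itemize}
Then for all small $\vr$ there is a solution with properties $(1)$--$(3)$ and $y_\vr\in O$. In cases $(a)$ and $(b)$, which include $O=M$, we have $\Scal(y_\vr)\to\inf_O\Scal$ and $\Scal(y_\vr)\to\sup_O\Scal$ respectively.
\end{Thm}

The next theorem answers the question about \eqref{Aubin}. Note that round spheres satisfy $(H)$, and that hyperbolic surfaces with arbitrarily large injectivity radius are obtained by taking finite covers.

\begin{Thm}\label{counter}
For each $n\ge6$ there is $t_0>0$ with the following property. Let $0<|\log\vr|<t_0$, and let $(\Sigma,g_\Sigma)$ be a closed oriented hyperbolic surface with injectivity radius at least $1/|\log\vr|$. Give $N=\Sigma\times S^{n-2}$ the metric $\vr^{-2}g_\Sigma\oplus g_{S^{n-2}}$ and any spin structure. Then every nonzero $C^1$ solution of \eqref{SY} on $N$ satisfies
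\[
\int_N|\phi|^p>\Big(\frac n2\Big)^n\omega_n .
\]
Consequently equality holds in \eqref{Aubin}, and no smooth metric attains the infimum.
\end{Thm}

\begin{Rem}
\begin{itemize}
\item[a)] The Weyl tensor of these manifolds vanishes nowhere. Thus the statement of \cite[Theorem 1.1]{SX2} is false. A gap in its proof was acknowledged by Wei and Xu \cite{WX}. They also showed that the Weyl tensor raises the energy of a centered bubble when a certain Clifford four-form vanishes, and they left open whether another test spinor could give strictness. Theorem \ref{counter} uses the same sign, but it excludes all competitors.
\item[b)] We do not prove that $U_\xi$ has least energy among all solutions of \eqref{lim}. The symmetry conjecture of \cite[Remark 1.2]{BX} therefore remains open, and we do not claim that the solution of \cite{BX} is one of ours. Theorem \ref{main} keeps $(H)$ and the parity assumption of \cite{BX}. Theorem \ref{counter} leaves the dimensions $n\le5$ open.
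\end{itemize}
\end{Rem}

For the scalar equation $-\vr^2\Delta u+u=u^{p-1}$, least energy solutions concentrate at maxima of the scalar curvature \cite{BP}, and there are spikes at its stable critical points \cite{MP}. Theorem \ref{main} is the spinorial counterpart of \cite{MP}, with the sign of the curvature term reversed. In the scalar case the nondegeneracy of the profile is classical. For Dirac equations, radial solutions have been found by shooting \cite{CV,Bo}, and nondegeneracy was proved for a related model near the nonrelativistic limit \cite{LR}. Theorem \ref{profile} needs no small parameter.

\subsection{Outline of the paper}

Section \ref{sec2} fixes notation. In Section \ref{sec3} we construct the profile by shooting inside a region bounded by two barriers. One barrier gives the sign of $c_*$, and the other gives nondegeneracy. Section \ref{sec4} carries out a Lyapunov--Schmidt reduction in the manner of \cite{AM,MP}. Section \ref{sec5} contains the proofs of Theorems \ref{main} and \ref{counter}. The proof of Theorem \ref{counter} is independent of Sections \ref{sec3} and \ref{sec4}.

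\section{Spinor bundles and the reduced equation}\label{sec2}

We recall the setting of \cite[Sections 2 and 3]{BX}. If $m$ is even, let $\mbs$ be the spinor bundle of $M$ and $\omega_0$ its chirality operator. If $m$ and $m_2$ are odd, let $\mbs$ be the sum of two copies of the spinor bundle, with opposite Clifford multiplications, and put $\omega_0(\psi_1,\psi_2)=i(\psi_2,-\psi_1)$. In both cases the spinor bundle of $N$ is $\mbs\otimes\mbs(M_2)$, and
\[
D_{g_\vr}=\vr D\otimes1+\omega_0\otimes D^{M_2}.
\]
So $\psi\otimes\varphi_\lambda$ solves \eqref{SY} exactly when $\vr D\psi+\lambda\omega_0\psi=|\psi|^{p-2}\psi$. Put $\omega={\rm sgn}(\lambda)\,\omega_0$ and replace $(\vr,\psi)$ by $(\vr/|\lambda|,\,|\lambda|^{-(n-1)/2}\psi)$. This gives \eqref{red}.

The operator $\omega$ is a parallel Hermitian involution that anticommutes with Clifford multiplication by vectors. Its eigenbundles $\mbs^\pm$ have complex rank $2^{[(m-1)/2]}$. Vectors and two-forms act skew-symmetrically on spinors, and $X\cdot X=-|X|^2$.

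On $\R^m$ we use the polar form of the Dirac operator,
\begin{equation}\label{polar}
D=\hat x\cdot\Big(\partial_r-\frac{\sL}{r}\Big),\qquad \sL^2+(m-2)\sL=-\Delta_{S^{m-1}} .
\end{equation}
Here $\sL$ is a symmetric operator on the unit sphere that preserves $\mbs^\pm$. It is given by $\sL(Y\xi)=\hat x\cdot\nabla Y\cdot\xi$ for a function $Y$ on the sphere and a constant spinor $\xi$. It vanishes on constants. On spherical harmonics of degree $\ell\ge1$ its eigenvalues are $\ell$ and $-(\ell+m-2)$.

\section{The equation on Euclidean space: the profile}\label{sec3}

In this section
\[
k=n-m\ge1,\qquad \mu=m-1,\qquad \nu=n-1=\mu+k .
\]
The spinor $U_\xi$ solves \eqref{lim} if and only if
\begin{equation}\label{ode}
v'=-(V+1)u,\qquad u'+\frac\mu r\,u=(V-1)v,\qquad \rho:=u^2+v^2,\quad V:=\rho^{1/\nu}.
\end{equation}

\subsection{Shooting between two barriers}

For each $V_0>1$ there is a unique solution of \eqref{ode} with $u(0)=0$, $v(0)>0$ and $V(0)=V_0$. The functions $v$ and $u/r$ are smooth and even in $r$, and they depend continuously on $V_0$. The solution is global because $\rho'\le2\rho$, and $\rho$ never vanishes. Write $(v,u)=\sqrt\rho\,(\cos\frac\theta2,\sin\frac\theta2)$ with $\theta(0)=0$, and set
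\begin{gather*}
c=\cos\theta,\qquad z=\sin\theta,\qquad q=\frac z{2r},\qquad X=\frac Vn,\qquad \beta=c+\mu q,\qquad P=r^m\rho,\\
w=\beta-\nu X,\qquad e=V-\beta=X-w,\qquad F=q-\beta w,\qquad G=kX\beta^2+nX-2\beta+\mu q^2 .
\end{gather*}
From \eqref{ode} we get, wherever $q\neq0$,
\begin{equation}\label{flow}
\begin{gathered}
\theta'=2e,\qquad -\frac{r\rho'}{\rho}=-\frac{\nu rV'}{V}=2rz+\mu(1-c)=\frac{(1-c)(1+\beta)}{q},\\
rq'=ce-q,\qquad r\beta'=\mu(ce-q)-\frac{z^2e}{q}.
\end{gathered}
\end{equation}
Since $rP'/P=1+\mu c-z^2/q$, these give three identities, the last one where $\beta\ne0$:
\begin{equation}\label{three}
(Pq)'=r^\mu\rho\,(Vc-1),\qquad (Pw)'=r^\mu\rho\,(c-kX),\qquad \Big(\frac{PF}{\beta}\Big)'=r^\mu\rho\,\frac{G}{\beta^2}.
\end{equation}
In particular, at $r=0$ we have
\begin{equation}\label{zero}
mq=V_0-1,\qquad mw=1-kX,\qquad m\beta F=G .
\end{equation}

We look for a solution that stays in the region $\{w>0,\ F>0\}$. The next lemma shows that no solution touches the boundary of this region from inside.

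\begin{Lem}\label{tangent}
Let $r_1\ge0$, and assume that $q>0$ and $0\le\theta<\pi$ at $r_1$.
\begin{itemize}
\item[$(1)$] If $w\le0$ and $c=kX$ at $r_1$, then $(c-kX)'<0$ just to the right of $r_1$.
\item[$(2)$] If $w>0$ and $F=G=0$ at $r_1$, then $G'<0$ just to the right of $r_1$.
\end{itemize}
\end{Lem}

\begin{proof}
(1) By \eqref{flow},
\[
(c-kX)'=2z\Big[w-X+\frac{kX(1+\nu X+w)}{\nu(1+c)}\Big].
\]
At $r_1$ the bracket is at most its value for $w=0$, which is $-\mu X/(\nu+k\nu X)<0$.

(2) Put $K=\beta X(k\beta^2+n)/\nu$. We have
\[
G'=(k\beta^2+n)X'+2(kX\beta-1)\beta'+2\mu qq',\qquad kX\beta-1=\frac{G-e-\mu q^2}{\beta}.
\]
Using \eqref{flow} and $\mu q=\beta-c$, we find
\begin{align}
-\tfrac12\beta q\,rG'+qG\,r\beta'
&=\tfrac12(1-c)(1+\beta)K-(1-\beta c)e^2-(\beta-c)\,q\,(2e-cq)\notag\\
&=(1-c)J+\tfrac12(1+c)(\beta-1)(e-q)^2,\label{Gprime}
\end{align}
where
\[
J=(1+c)q^2+\tfrac12(1+\beta)\big(K-(e+q)^2\big).
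\]
For the second equality, both sides are quadratic polynomials in $c$ with the same leading coefficient, and they agree at $c=\pm1$.

We claim that $\beta>1$ and $J>0$ at $r_1$. There $q=\beta w$ and $\beta=\nu X+w>0$, so the equation $G=0$ reads
\begin{equation}\label{G0}
(\beta^2-1)(kX+w)=(1+\beta c)\,w+(\mu-1)X .
\end{equation}
If $\beta\le1$, the right side is positive and the left side is not. Hence $\beta>1$.

Put $s=(\beta-1)w$. Then $0<s<q$ and $e+q=X+s$. Dropping the term $(\beta^2-1)kX$ in \eqref{G0} gives $(\beta+2)s\le(1+c)q+(\mu-1)X$. Therefore
\[
(e+q)^2\le\frac{(1+c)q^2}{1+\beta}+X(X+ms).
\]
Now $X<\beta/\nu$, and $s=(\beta-1)(\beta-c)/(\mu\beta)\le(\beta^2-1)/(\mu\beta)$. Also $\beta^2-m\le\beta^4/(4m)$ and $k/\nu\ge1/m$. It follows that
\[
X+ms\le\frac\beta\nu+\beta+\frac{\beta^2-m}{\mu\beta}\le\frac\beta\nu+\beta+\frac k\nu\beta^3=\frac KX .
\]
Thus $J\ge\frac12(1+c)q^2>0$, which proves the claim.

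If $r_1>0$, then \eqref{Gprime} gives $G'(r_1)<0$. If $r_1=0$, then $G\,r\beta'=O(r^4)$ by evenness, while $1-c\sim2q(0)^2r^2$. So \eqref{Gprime} gives $G'<0$ for small $r>0$.
\end{proof}

\begin{Prop}\label{exist}
For some $V_0>1$ we have $w>0$ and $F>0$ on $[0,\infty)$. This solution satisfies $u,v>0$ and $\rho'<0$ for $r>0$, $\rho'/\rho\to-2$ as $r\to\infty$, and
\begin{equation}\label{key}
V(1+\beta)<(1+V)^2 .
\end{equation}
\end{Prop}

\begin{proof}
Let $r_*\in[0,\infty]$ be the first radius at which $w\le0$ or $F\le0$. On $(0,r_*)$ we have $\beta>0$ and $q>\beta w>0$, so $0<\theta<\pi$.

Suppose that $r_*<\infty$. We claim that $q(r_*)>0$. For $r_*=0$ this follows from \eqref{zero}. If $r_*>0$ and $q(r_*)=0$, then $w=0$ and $c=\beta>0$ at $r_*$. Hence $\theta(r_*)=0$ and $\theta'(r_*)=2X>0$, which contradicts $\theta>0$ on $(0,r_*)$.

Since $q=F+\beta w$ and $\beta>0$, exactly one of $w$ and $F$ is nonpositive at $r_*$. That function is negative just after $r_*$. Indeed, if it vanishes at $r_*$, then the corresponding quantity $c-kX$ or $G$ is nonpositive there, by \eqref{three} or \eqref{zero}. By Lemma \ref{tangent} this quantity is negative just after $r_*$, and \eqref{three} applies.

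Hence the values $V_0$ that exit through $w$, and those that exit through $F$, form disjoint open subsets of $(1,\infty)$. By \eqref{zero}, the first set contains all $V_0>n/k$, and the second contains all $V_0$ close to $1$. Since $(1,\infty)$ is connected, some $V_0$ has $r_*=\infty$.

For this solution $0<\theta<\pi$, so $u,v>0$ and $V$ decreases. Moreover $w^2<\beta w<q\le1/(2r)$, so $w\to0$. As $\theta$ is bounded and $\theta'=2(X-w)$, also $V\to0$. Then $c=\nu X+w-\mu q\to0$, and $\rho'/\rho\to-2$ by \eqref{flow}.

Finally, $\beta w<q\le\mu q<\beta+1$. Thus $\beta=\nu X+w<V+1+1/\beta$. This implies $\beta<V+1+1/V$, which is \eqref{key}.
\end{proof}

From now on $(u,v)$ is this solution. It satisfies Theorem \ref{profile}(1), and by \eqref{ode} each derivative of $U_\xi$ is bounded by a multiple of $|U_\xi|$.

\subsection{The curvature constant}

Multiply the first two identities in \eqref{three} by $r^2$ and integrate. With integrals over $\R^m$, this gives
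\begin{equation}\label{moments}
\int r^2\rho\,(Vc-1)=-2\int r^2\rho\,q,\qquad \int r^2\rho\,(kX-c)=2\int r^2\rho\,w .
\end{equation}
Since $\mu(q-X)=w+kX-c$, we obtain
\begin{equation}\label{cstar}
c_*:=\frac1{12m}\int r^2\rho\,(q-X)=\frac1{4m(m-1)}\int r^2\rho\,w>0 .
\end{equation}
For unit vectors $e_i,e_j$ orthogonal to $x$ we have $\partial_jU_\xi=-\frac ur\,e_j\cdot\xi$. Hence $\ip{\partial_jU_\xi}{e_i\cdot U_\xi}=-\rho q\ip{e_i}{e_j}$, and
\begin{equation}\label{ThetaU}
\Theta(y,U_\xi)=\frac1{12}\int\Ric_y(x,x)\,\rho\,(X-q)=-c_*\Scal(y).
\end{equation}
This proves Theorem \ref{profile}(3).

\begin{Rem}\label{signrem}
The term with $q$ in \eqref{ThetaU} is the second term of \eqref{Theta}. The conclusion $c_*>0$ holds for every regular, exponentially decaying solution of \eqref{ode} with $u,v>0$. Indeed, $Pw$ vanishes at $0$ and at $\infty$, and by Lemma \ref{tangent}(1) it has no nonpositive interior minimum. So $w>0$.
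\end{Rem}

\subsection{Nondegeneracy}

We now prove Theorem \ref{profile}(2). Let $\phi=\phi^++\phi^-\in H^1$ be in the kernel; it is smooth. Put $f=\phi^+$ and $\dot V=\frac{2V}{\nu\rho}\ip{U_\xi}{\phi}$. The linearized equation is
\[
D\phi^-+(1-V)f=\dot V v\,\xi,\qquad Df-(1+V)\phi^-=-\dot Vu\,\hat x\cdot\xi .
\]
We eliminate the lower component, as in \cite{DES}. Set
\[
B=\frac1{1+V},\qquad T=\frac{\nu\rho}{2V}+Bu^2 .
\]
Then $\phi^-=B(Df+\dot Vu\,\hat x\cdot\xi)$ and $T\dot V=v\ip\xi f-Bu\ip{\hat x\cdot\xi}{Df}$. So $\phi$ is determined by $f$, and $f$ lies in the kernel of the form
\begin{gather*}
Q(f)=Q_0(f)-\int\frac{\big(v\ip{\xi}{f}-Bu\ip{\hat x\cdot\xi}{Df}\big)^2}{T},\\
Q_0(f)=\int B|Df|^2+(1-V)|f|^2
\end{gather*}
on $H^1(\R^m,\mbs^+)$.

\medskip\noindent\emph{Step 1: splitting.}
Let $Y$ run through an orthonormal basis of real spherical harmonics of positive degree, with $-\Delta Y=\Lambda Y$; thus $\Lambda\ge\mu$. Put $Z_Y=\sL(Y\xi)$. This spinor is pointwise orthogonal to $\xi$, and by \eqref{polar}
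\[
\|Z_Y\|^2_{L^2(S^{m-1})}=\Lambda,\qquad \sL Z_Y=\Lambda Y\xi-(\mu-1)Z_Y .
\]
The real spaces $E_0=\R\xi$ and $E_Y={\rm span}\{Y\xi,Z_Y\}$ are mutually orthogonal and $\sL$-invariant. On their orthogonal complement $E^\perp$, both $\ip\xi f$ and $\ip\xi{\sL f}$ vanish. Hence $Q$ is block diagonal for this decomposition, and $Q=Q_0$ on $E^\perp$. We treat the blocks separately.

In Steps 2--4 we compute with smooth functions compactly supported in $\R^m\setminus\{0\}$. These are dense in $H^1$, and the resulting lower bounds extend to $H^1$ by Fatou's lemma.

\medskip\noindent\emph{Step 2: three formulas.}
For an $\mbs^+$-valued function $h$, integration by parts with \eqref{ode} gives
\[
Q_0(vh)=\int Bv^2|Dh|^2+\frac{2uv}r\ip h{\sL h}.
\]
By \eqref{polar}, $\int a\,(|Dh|^2-|\nabla h|^2)=\int\frac{a'}r\ip h{\sL h}$ for any radial weight $a$. Since $(Bv^2)'=B'v^2-2uv$, we get
\begin{equation}\label{gsr}
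Q_0(vh)=\int v^2\Big(B|\nabla h|^2+\frac{B'}r\ip{h}{\sL h}\Big).
\end{equation}
For a radial function $h$ and $\ell\ge1$, expanding $\int Bv^2(h'-\ell h/r)^2\ge0$ gives
\begin{equation}\label{hardy}
\int Bv^2\Big(h'^2+\ell(\ell+\mu-1)\frac{h^2}{r^2}\Big)\ge\ell\int(2uv-B'v^2)\frac{h^2}r .
\end{equation}
Finally put $\delta=BV(1-c)/\nu$, so that $0<\delta<1$. Note that $2uv=v^2(1-c)/(rq)$ and $\mu q<1+\beta$. So \eqref{flow} and \eqref{key} give
\begin{equation}\label{small}
\begin{gathered}
0<B'v^2=2uv\,\frac{V(1+\beta)}{\nu(1+V)^2}<\frac{2uv}{\nu},\\
\frac{\mu B\delta v^2}{r}=2uv\,\frac{\mu qV}{\nu(1+V)^2}<\frac{2uv}\nu .
\end{gathered}
\end{equation}

\medskip\noindent\emph{Step 3: the block $E^\perp$.}
Let $h$ take values in the spherical harmonics of degree $\ell\ge1$. By \eqref{gsr} and \eqref{hardy},
\[
Q_0(vh)\ge\int\big(2\ell uv-(2\ell+\mu-1)B'v^2\big)\frac{|h|^2}{r}.
\]
The weight is positive by \eqref{small}, because $2\ell+\mu-1\le m\ell\le\nu\ell$. For $\ell=0$ we have $Q_0(vh)=\int Bv^2|h'|^2$. So the kernel in this block consists of the spinors $f=v\xi'$ with $\xi'$ constant and $\ip\xi{\xi'}=0$. They correspond to $\phi=U_{\xi'}$.

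\medskip\noindent\emph{Step 4: the blocks $E_Y$.}
Write $f=\eta(r)Y\xi+v\,h(r)Z_Y$, and put
\[
\tau=\frac{\Lambda vh}r,\qquad A=B-\frac{B^2u^2}T>0,\qquad C=\frac{Buv}T .
\]
Then $(B-A)/A=\delta$. In this step, integrals are taken with respect to $r^\mu dr$. We have
\[
\Big(\partial_r-\frac\sL r\Big)f=(\eta'-\tau)\,Y\xi+\Big(\frac{r(r^\mu\tau)'}{\Lambda r^\mu}-\frac\eta r\Big)Z_Y .
\]
After an integration by parts, the mixed terms of $Q$ are
\[
2\int\tau\big((B-A)\eta'+(B'-C)\eta\big).
\]
The translations give kernel elements with $\eta=v'<0$, $h=0$ and $\Lambda=\mu$. Hence $(B-A)v''+(B'-C)v'=0$, and $v'$ solves the Euler equation of the $\eta$-part of $Q$ for $\Lambda=\mu$. Put $\chi=v'(\eta/v')'$. Jacobi's substitution then gives
\begin{align*}
Q(f)&=\int\Big(A\chi^2+(\Lambda-\mu)\frac{B\eta^2}{r^2}+2(B-A)\chi\tau-(B-A)\tau^2\Big)+Q_0(vhZ_Y)\\
&=\int\Big(A(\chi+\delta\tau)^2+(\Lambda-\mu)\frac{B\eta^2}{r^2}\Big)+\Lambda R(h),
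\end{align*}
where, by \eqref{gsr},
\[
R(h)=\int v^2\Big(Bh'^2+\Lambda(1-\delta)\frac{Bh^2}{r^2}-(\mu-1)\frac{B'h^2}{r}\Big).
\]
Since $\delta<1$ and $\Lambda\ge\mu$, inequality \eqref{hardy} with $\ell=1$ yields
\[
R(h)\ge\int\Big(2uv-\mu B'v^2-\frac{\mu B\delta v^2}{r}\Big)\frac{h^2}r .
\]
The weight is positive by \eqref{small}, because $\mu+1\le\nu$. So $Q(f)=0$ forces $h=0$ and $\eta={\rm const}\cdot v'$, and it forces $\eta=0$ unless $\Lambda=\mu$. Only the translations remain.

\medskip\noindent\emph{Step 5: the radial block $E_0$.}
Here $\phi$ is a regular solution of the linearization of \eqref{ode}. Let $\vartheta$ and $y$ be the corresponding variations of $\theta$ and $\log V$. By \eqref{flow},
\[
(r^\mu\rho\,\vartheta)'=2r^\mu\rho Vy,\qquad y'=-\frac{2\beta}\nu\,\vartheta,\qquad \vartheta(0)=0 .
\]
If $\phi\ne0$ we may assume $y(0)=1$, so that $\vartheta>0$ for small $r>0$. We compare with
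\[
\vartheta_0=rV,\qquad y_0=\frac12\Big(m+\frac{nrV'}V\Big).
\]
This pair satisfies the first equation. Since $(2rz+\mu(1-c))'=4r(q+\beta e)$, it also satisfies $y_0'+\frac{2\beta}\nu\vartheta_0=-\frac{2n}\nu\,rF$. Hence the function $W=r^\mu\rho\,(\vartheta_0y-\vartheta y_0)$ obeys
\[
W(0)=0,\qquad W'=\frac{2n}{\nu}\,PF\,\vartheta .
\]
Recall that $F>0$. At a first positive zero of $\vartheta$ we would have $W>0$ and $y\le0$, which is impossible. So $\vartheta>0$ for all $r>0$, and $W$ is positive and increasing. On the other hand $|W|\le C(1+r)^m|U_\xi||\phi|$, so $W$ is integrable on $(0,\infty)$. This contradiction completes the proof of Theorem \ref{profile}.\qed

\section{Variational setting}\label{sec4}

We work on $M_\vr=(M,\vr^{-2}g)$, and all norms refer to this metric. Equation \eqref{red} becomes
\[
\cF(\psi):=(D+\omega)\psi-\cN(\psi)=0,\qquad \cN(\psi)=|\psi|^{p-2}\psi .
\]
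The manifolds $M_\vr$ have uniformly bounded geometry, and
\[
\|(D+\omega)\psi\|_2^2=\|D\psi\|_2^2+\|\psi\|_2^2 .
\]
By the Lichnerowicz formula, $D+\omega:H^1\to L^2$ is therefore an isomorphism with uniform bounds. Since $n\ge m+1$, we have $2<p\le3$, and $H^1$ embeds uniformly and subcritically in $L^{2(p-1)}$. So $\cF:H^1\to L^2$ is $C^1$, and $\cF'$ is uniformly H\"older continuous.

\subsection{The approximate solutions}

Let $\cZ$ be the unit sphere bundle of $\mbs^+$. Fix $r_0>0$ with $2r_0$ smaller than the injectivity radius of $M$. Fix a cut-off function $\chi$ that equals $1$ on $[0,r_0]$ and $0$ on $[2r_0,\infty)$. For $\zeta=(y,\xi)\in\cZ$ put
\[
\Psi_\zeta(x)=\chi(\vr|x|)\,U_\xi(x).
\]
Here $x$ are normal coordinates of $M_\vr$ at $y$, and $\mbs$ is trivialized by parallel transport along rays. In this trivialization $D$ differs from the Euclidean operator by $O(\vr^2|x|^2)\partial+O(\vr^2|x|)$.

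Let a dot denote the derivative along a unit tangent vector of $\cZ$, for the metric induced by $\vr^{-2}g$ and the spin connection. Up to $O(\vr^2)$ in $H^1$, the spinors $\dot\Psi_\zeta$ are cut-off elements of the kernel in Theorem \ref{profile}(2), and they span that kernel in the limit. The second derivatives of $\zeta\mapsto\Psi_\zeta$ are bounded in $L^2$. By the exponential decay of $U_\xi$,
\begin{equation}\label{err}
\|\cF(\Psi_\zeta)\|_2+\|\cF'(\Psi_\zeta)\dot\Psi_\zeta\|_2=O(\vr^2).
\end{equation}

\begin{Lem}\label{energy}
$\cL_\vr(\Psi_\zeta)=E_*+c_*\Scal(y)\,\vr^2+O(\vr^3)$ in $C^1(\cZ)$, with respect to a fixed metric on $\cZ$.
\end{Lem}

\begin{proof}
The cut-off contributes exponentially small terms, which we omit. The radially parallel extension of $\xi$ satisfies
\[
D\xi=-\frac{\vr^2}4\Ric_y(x)\cdot\xi+O(\vr^3|x|^2).
\]
This follows from the radial gauge formula $\nabla_i\xi=\frac12R^{\mbs}(x,e_i)\xi+\cdots$ and the identity $\sum_ie_i\cdot R^\mbs(e_i,x)=\frac12\Ric(x)$. Also
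\[
d\vol=\Big(1-\frac{\vr^2}6\Ric_y(x,x)+O(\vr^3|x|^3)\Big)dx .
\]
We have $\frac12\int\ip{D\Psi_\zeta}{\Psi_\zeta}=\int\ip{D(v\xi)}{-u\,\partial_r\cdot\xi}$. Up to terms of order $\vr^3$, the energy density is therefore
\[
\frac12\rho X-\frac12\rho\,(Vc-1)+\frac{\vr^2}4\rho q\Ric_y(x,x).
\]
By \eqref{three}, the zeroth order term integrates to $E_*$. By \eqref{moments} and \eqref{cstar}, the coefficient of $\vr^2$ is
\[
\frac{\Scal(y)}m\int r^2\rho\,\Big(\frac q4-\frac16\Big(\frac X2+q\Big)\Big)=c_*\Scal(y).
\]
The Taylor remainders depend smoothly on $\zeta$, so the expansion holds in $C^1$.
\end{proof}

\subsection{The reduced action}

Let $T_\zeta$ be the span of the $\dot\Psi_\zeta$, and let $\Pi_\zeta$ be the $L^2$-projection onto $T_\zeta^\perp$.

\begin{Prop}\label{LS}
For small $\vr$ there is a $C^1$ map $\zeta\mapsto\phi_\zeta\in H^1\cap T_\zeta^\perp$, equivariant under constant phases, such that
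\[
\Pi_\zeta\cF(\Psi_\zeta+\phi_\zeta)=0,\qquad\|\phi_\zeta\|_{H^1}=O(\vr^2).
\]
The function $I_\vr(\zeta)=\cL_\vr(\Psi_\zeta+\phi_\zeta)$ satisfies
\begin{equation}\label{I}
I_\vr=E_*+c_*\Scal(y)\,\vr^2+O(\vr^3)\quad\text{in }C^1(\cZ).
\end{equation}
Its critical points give solutions $\Psi_\zeta+\phi_\zeta$ of \eqref{red}, and distinct critical points give distinct solutions.
\end{Prop}

\begin{proof}
We first show that $\|\phi\|_{H^1}\le C\|\Pi_\zeta\cF'(\Psi_\zeta)\phi\|_2$ for $\phi\perp T_\zeta$. Otherwise there are $\vr_j\to0$, $\zeta_j$ and $\phi_j\perp T_{\zeta_j}$ with $\|\phi_j\|_{H^1}=1$ for which the right side tends to $0$. By \eqref{err} and symmetry, $\cF'(\Psi_{\zeta_j})\phi_j\to0$ in $L^2$. In normal coordinates, a subsequence of $\phi_j$ converges weakly to an element of the kernel in Theorem \ref{profile}(2) that is orthogonal to this kernel. So the limit is zero. By Rellich's theorem and the decay of $U_\xi$, we get $\cN'(\Psi_{\zeta_j})\phi_j\to0$ in $L^2$. Thus $(D+\omega)\phi_j\to0$ in $L^2$, a contradiction.

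The projected operator is Fredholm of index zero, so it is uniformly invertible. The contraction principle, \eqref{err} and the implicit function theorem now give $\phi_\zeta$.

Drop the index $\zeta$, and put $S=\cF(\Psi+\phi)\in T_\zeta$, so that $\|S\|_2=O(\vr^2)$. Differentiating the relation $\phi\perp T_\zeta$ gives $(S,\dot\phi)_2=O(\vr^2\|S\|_2)$. Hence
\[
\dot I_\vr=(S,\dot\Psi)_2+O(\vr^2\|S\|_2).
\]
In particular $S=0$ at critical points of $I_\vr$. Next we use the pointwise bound
\[
|\cN(\Psi+\phi)-\cN(\Psi)-\cN'(\Psi)\phi|\le C\min\{|\Psi|^{p-3}|\phi|^2,\ |\phi|^{p-1}\}.
\]
We have $|\dot\Psi|\le C|\Psi|$ for $|x|\le r_0/\vr$, and $\dot\Psi$ is exponentially small elsewhere. Together with \eqref{err} this gives $\dot I_\vr=(\cF(\Psi),\dot\Psi)_2+O(\vr^4)$. Also $I_\vr=\cL_\vr(\Psi)+O(\vr^4)$. Passing to a fixed metric on $\cZ$ costs a factor $\vr^{-1}$, so \eqref{I} follows from Lemma \ref{energy}.

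Finally, $\{\Psi_\zeta\}$ is an embedded submanifold of $L^2$ with a tubular neighborhood of uniform size. So $\zeta\mapsto\Psi_\zeta+\phi_\zeta$ is injective for small $\vr$.
\end{proof}

\section{Proof of the main results}\label{sec5}

\subsection{Spikes at critical points of the scalar curvature}

\begin{proof}[Proof of Theorem \ref{main}]
The function $I_\vr$ descends to the projective bundle $\mathbb P(\mbs^+)$. Its fiber is $\mathbb{CP}^{d-1}$, where $d=2^{[(m-1)/2]}$. By the Leray--Hirsch theorem, the cup length of $\mathbb P(\mbs^+)$ is at least ${\rm cl}(M)+d-1$. So $I_\vr$ has at least ${\rm cl}(M)+d$ critical points there, by Lusternik--Schnirelmann theory. Property (3) follows from \eqref{I}, since $c_*\neq0$.

In cases $(a)$ and $(b)$, minimize or maximize $I_\vr$ over the part of $\mathbb P(\mbs^+)$ above $\overline O$. By \eqref{I} and $c_*>0$, the extremum lies above $O$, and $\Scal(y_\vr)$ has the stated limit. In case $(c)$, the field $\nabla I_\vr$ is homotopic to the horizontal lift of $\nabla\Scal$, without zeros above $\partial O$. Its total index above $O$ is therefore $\chi(\mathbb{CP}^{d-1})=d$ times that of $\nabla\Scal$. So it has a zero there.

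Let $\psi_\vr=\Psi_\zeta+\phi_\zeta$ be one of these solutions. The equation is subcritical, so elliptic bootstrapping on unit balls of $M_\vr$ bounds $\psi_\vr$ uniformly in $C^1$. Since $\|\phi_\zeta\|_2\to0$, also $\|\phi_\zeta\|_\infty\to0$. This gives (2).

For (1), let $0<\gamma<1$ and $E=\exp(\gamma\dist_{M_\vr}(\cdot,y_\vr))$. Then
\[
\|E\psi_\vr\|_2\le\|(D+\omega)(E\psi_\vr)\|_2\le\big\||\psi_\vr|^{p-2}E\psi_\vr\big\|_2+\gamma\|E\psi_\vr\|_2 .
\]
Outside a ball of fixed radius in $M_\vr$ we have $|\psi_\vr|^{p-2}\le(1-\gamma)/2$. So $\|E\psi_\vr\|_2$ is bounded, and local elliptic estimates give (1).
\end{proof}

\subsection{Bubbles on the sphere}

From here on $n\ge6$, $k=n-2$, $p'=\frac{2n}{n+1}$ and $S_n=(\frac n2)^n\omega_n$. Let
\[
\cE(\psi)=\int\frac12\ip{D\psi}\psi-\frac1p|\psi|^p,\qquad \cE'(\psi)=D\psi-\cN(\psi).
\]
Under a conformal change $g\mapsto e^{2f}g$ we always transform $\psi\mapsto e^{-(n-1)f/2}\psi$. Then $\cE(\psi)$, $\|\psi\|_p$, $\|D\psi\|_{p'}$ and $\|\cE'(\psi)\|_{p'}$ are invariant. We use two known facts about the round sphere.
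\begin{itemize}
\item[(B1)] Every nonzero $H^{1/2}$ solution of \eqref{SY} on $S^n$ has $\int|\psi|^p\ge S_n$ \cite{Is1}. Equality holds exactly when, for some conformal metric of constant curvature $1$, the solution is a Killing spinor with $\nabla_X\kappa=-\frac12X\cdot\kappa$ and $|\kappa|^{p-2}=\frac n2$ \cite[Theorem 1.2]{BMW}.
\item[(B2)] The solutions with $\int|\psi|^p=S_n$ form a smooth finite-dimensional manifold $\cM$, and $T_\kappa\cM=\ker(D-\cN'(\kappa))$ for every $\kappa\in\cM$ \cite{Is2}.
\end{itemize}
A circle or a point $\Gamma\subset S^n$ is removable for $L^p$ solutions of \eqref{SY} and of its linearization. Indeed, there are cut-off functions that vanish near $\Gamma$, tend to $1$ off $\Gamma$, and whose gradients tend to $0$ in $L^{p'}$.

Let $\cG=O(2)\times O(k)$ act on $S^n\subset\R^2\oplus\R^k\oplus\R$. We identify the spinor bundles of different metrics as in \cite{BG}.

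\begin{Lem}\label{operator}
Let $g$ be a $\cG$-invariant metric on an invariant open subset of $S^n$. Write $g(b\,\cdot,b\,\cdot)=g_{S^n}$ with $b$ symmetric and positive, and assume $\det b=1$. Then
\begin{equation}\label{Db}
D_g=\sum_ie_i\cdot\nabla_{be_i}+\frac12(\dv b)\,\cdot\ ,
\end{equation}
where the right side refers to $g_{S^n}$. Moreover $\ip{D_g\kappa}\kappa=\frac{\tr b}n|\kappa|^p$ for every $\kappa\in\cM$.
\end{Lem}

\begin{proof}
By \cite{BG} (see also \cite[Proposition 3.2]{AGHM}), $D_g-\sum e_i\cdot\nabla_{be_i}$ is Clifford multiplication by the sum of a vector field and a three-form. Both are built naturally from the two metrics. Vectors act skew-symmetrically and three-forms act symmetrically, and the two volume forms agree. Since $D_g$ is symmetric, the vector field must be $\frac12\dv b$.

The three-form is $\cG$-invariant. At a generic point the isotropy group $O(1)\times O(k-1)$ contains the reflections in $n-2$ mutually orthogonal tangent directions. Each basic three-form is reversed by one of these reflections. So the three-form vanishes.

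By (B1) and the conformal change formula for the spin connection,
\[
\nabla_X\kappa=-\tfrac1n|\kappa|^{p-2}X\cdot\kappa+\alpha(X)\kappa+X\cdot Y\cdot\kappa
\]
for a real one-form $\alpha$ and a vector field $Y$. As $\sum e_i\cdot be_i=-\tr b$, the spinor $D_g\kappa-\frac{\tr b}n|\kappa|^{p-2}\kappa$ is a vector field times $\kappa$. It is therefore orthogonal to $\kappa$.
\end{proof}

\subsection{Solutions at or below the critical level}

Up to scaling, the metric in Theorem \ref{counter} is $g_t=g_\Sigma\oplus e^{2t}g_{S^k}$ with $t=\log\vr$. Suppose that the first assertion of the theorem fails. Then there are $t_j\to0$ with $t_j\ne0$, surfaces $\Sigma_j$ with injectivity radius at least $L_j=1/|t_j|$, and nonzero solutions $\psi_j$ on $N_j=(\Sigma_j\times S^k,g_{t_j})$ with
\begin{equation}\label{below}
\int_{N_j}|\psi_j|^p\le S_n .
\end{equation}
We pass to subsequences without comment.

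\begin{Lem}\label{sob}
$\|\phi\|_p+\|\phi\|_{p'}\le C\|D\phi\|_{p'}$ on $N_j$, with $C$ independent of $j$.
\end{Lem}

\begin{proof}
The scalar curvature $k(k-1)e^{-2t_j}-2$ is at least $4$ for large $j$. Pairing the Lichnerowicz formula with $|\phi|^{p'-2}\phi$ gives $\|\phi\|_{p'}\le\|D^2\phi\|_{p'}$. The $N_j$ have uniformly bounded geometry, so local elliptic estimates show that $D^{-2}:L^{p'}\to W^{2,p'}$ is uniformly bounded. Hence so is $D^{-1}=D\,D^{-2}:L^{p'}\to W^{1,p'}\subset L^p$.
\end{proof}

The next lemma moves the problem to the sphere and fixes the gauge.

\begin{Lem}\label{normal}
There exist a circle or a point $\Gamma\subset S^n$, numbers $\tau_j\to0$ with $\tau_j\neq0$, and a Killing spinor $\kappa\in\cM$ of $g_{S^n}$. There also exist $\cG$-invariant open sets $\Omega_j\subset S^n$ with $\cG$-invariant metrics $g_j$, conformal embeddings $(\Omega_j,g_j)\to N_j$, and functions $\chi_j\in C_c^\infty(\Omega_j,[0,1])$. They have the following properties.
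\begin{itemize}
\item[$(1)$] On each compact subset of $S^n\setminus\Gamma$ we have $\chi_j=1$ for large $j$. Moreover $\|\nabla\chi_j\|_{p'}=o(\tau_j)$ and $\vol(S^n\setminus\{\chi_j=1\})=o(\tau_j^2)$.
\item[$(2)$] $\|\psi_j-\chi_j\kappa\|_{L^p(N_j)}\to0$.
\item[$(3)$] $g_j(e^{H_j}\cdot,e^{H_j}\cdot)=g_{S^n}$, where $H_j$ is symmetric, trace free, and defined on $S^n$ minus a circle. We have $H_j\to0$ uniformly and in $C^\infty_{\rm loc}(S^n\setminus\Gamma)$, and $H_j/\tau_j\to H$ in $L^2\cap W^{1,p'}(S^n)$.
\item[$(4)$] $H\ne0$ and $\dv H=0$.
\end{itemize}
\end{Lem}

\begin{proof}
\emph{Step 1: the model.}
Write points of $S^n$ as $(x',x'')\in\R^2\oplus\R^{k+1}$, and let $\Gamma_0=\{x''=0\}$. Then
\[
\big(S^n\setminus\Gamma_0,\ |x''|^{-2}g_{S^n}\big)=\mathbb H^2\times S^k .
\]
The north pole $o$ has isotropy group $\cG$. Moreover $|x''|=1/\cosh s$, where $s$ is the distance from $o$ in the $\mathbb H^2$ factor.

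Let $x_j$ be a maximum point of $|\psi_j|$. Choose a covering $\mathbb H^2\times S^k\to N_j$ that sends $o$ to $x_j$ and is a local isometry for $g_{t_j}$. It embeds $\{s<L_j\}$. Take cut-off functions of $s$ that pass from $1$ to $0$ on $(L_j-1,L_j)$.

Normalize $g_t$ conformally so that it has the round volume form. The associated tensor is then $-tH^0$, where $H^0$ is the trace-free part of the projection $\Pi$ onto $TS^k$. It is bounded, and $|\nabla H^0|\le C/\dist(\cdot,\Gamma_0)$. We use stereographic coordinates $x\in\R^n$ centered at $o$, in which $\Gamma_0$ is a unit circle.

\emph{Step 2: the limit.}
Lemma \ref{sob} gives $\|\psi_j\|_{p'}\le C\|\psi_j\|_\infty^{p-2}\|\psi_j\|_{p'}$. So $\|\psi_j\|_\infty$ is bounded below. There are two cases.

\emph{Case A: $\|\psi_j\|_\infty$ is bounded.} Then $\psi_j$ converges in $C^1_{\rm loc}$ to a nonzero solution on $S^n\setminus\Gamma_0$. By \eqref{below}, removability and (B1), the limit lies in $\cM$.

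Round metrics of curvature $1$ in the conformal class correspond to future unit timelike vectors in $\R^{2,1}\oplus\R^{k+1}$. The isometry group of $\mathbb H^2\times S^k$ acts on the two summands separately. So, after composing the coverings with a fixed isometry, the vector belonging to our limit is fixed by $\cG$. The limit then becomes a Killing spinor $\kappa$ of $g_{S^n}$ after a fixed dilation $x\mapsto x/\delta$. Put $\delta_j=\delta$ and $\tau_j=t_j\delta^2$, and let $\Gamma$ be the dilated circle.

\emph{Case B: $\|\psi_j\|_\infty\to\infty$.} Choose a $\cG$-invariant vector field, supported near $o$, that equals $-\Pi(o)x$ close to $o$. Pull back $g_t$ by its flow at time $t$, and normalize the volume form again. The new tensor $H(t,x)$ is smooth near $x=0$, and it vanishes for $t=0$ and for $x=0$. It is even in $x$, because $-1\in\cG$. Hence
\[
H(t,x)=t\big(H_2(x)+O(|t||x|^2+|x|^4)\big),
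\]
with corresponding bounds on derivatives. Here $H_2$ is a homogeneous quadratic polynomial.

Now dilate by $x\mapsto x/\delta_j$, where $\delta_j$ is a constant multiple of $\|\psi_j\|_\infty^{-2/(n-1)}$. The solutions converge locally to a nonzero solution on $\R^n$ whose length is maximal at $0$. By \eqref{below} and (B1) it lies in $\cM$. For a suitable choice of the constant, it is a Killing spinor $\kappa$ of $g_{S^n}$. Put $\tau_j=t_j\delta_j^2$, and let $\Gamma$ be the south pole.

In both cases $\int|\kappa|^p=S_n$. So \eqref{below} leaves no mass outside large compact subsets of $S^n\setminus\Gamma$, which gives (2). Before the dilation, the cut-off takes place in a tube of radius $O(e^{-L_j})$ around $\Gamma_0$. Hence
\[
\|\nabla\chi_j\|_{p'}\le C\delta_j^{(n-1)/2}e^{-L_j},\qquad \vol(S^n\setminus\{\chi_j=1\})\le C\delta_j^ne^{-L_j}.
\]
Since $L_j=1/|t_j|$ and $n\ge6$, this gives (1).

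\emph{Step 3: convergence of the metrics.}
We show that (3) holds with some limit $\tilde H$ in place of $H$. In Case A, $H_j/\tau_j$ does not depend on $j$.

In Case B, $H_j/\tau_j\to H_2$ in $C^\infty_{\rm loc}(\R^n)$. Let $d$ be the spherical distance to the south pole. For $d\ge C\delta_j$ we have $|H_j/\tau_j|\le Cd^{-2}$ and $|\nabla H_j/\tau_j|\le Cd^{-3}$. These bounds lie in $L^2$ and $L^{p'}$ respectively, because $n\ge6$. On the remaining ball $\{d<C\delta_j\}$, scaling gives
\[
\|H_j\|_2\le C|t_j|\delta_j^{n/2}=o(\tau_j),\qquad\|\nabla H_j\|_{p'}\le C|t_j|\delta_j^{(n-1)/2}=o(\tau_j).
\]
So (3) follows by dominated convergence.

The Weyl tensor of $g_t$ is $e^{-2t}-1$ times a tensor whose limit as $t\to0$ vanishes nowhere. So in both cases the linearized Weyl tensor of $\tilde H$ is nonzero at $o$.

\emph{Step 4: the gauge.}
Let $\mathcal KZ$ be the trace-free part of $\frac12\mathcal L_Zg_{S^n}$. As in York's decomposition \cite{Y}, solve the elliptic system $\dv\mathcal KZ=\dv\tilde H$, with $Z$ orthogonal to the conformal Killing fields. Then $Z\in W^{1,2}\cap W^{2,p'}$ is $\cG$-invariant and smooth off $\Gamma$. The tensor $H=\tilde H-\mathcal KZ$ is divergence free. It is nonzero, because the linearized Weyl tensor of $\mathcal KZ$ vanishes.

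The set $\Gamma$ has codimension at least $5$, which exceeds $2p'$. So $Z$ can be approximated in $W^{1,2}\cap W^{2,p'}$ by invariant fields $Z'\in C_c^\infty(S^n\setminus\Gamma)$. Pull back $g_j$ by the flow of $Z'$ at time $\tau_j$, and normalize the volume form. For fixed $Z'$ this preserves (1), (2) and (3), and it replaces $\tilde H$ by $\tilde H-\mathcal KZ'$. Letting $Z'\to Z$ sufficiently slowly as $j\to\infty$, we obtain (3) and (4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
By Lemma \ref{normal}(2) and the inverse function theorem, there are $\kappa_j\in\cM$ with $\kappa_j\to\kappa$ such that $\Psi_j=\chi_j\kappa_j$ and $\phi_j=\psi_j-\Psi_j$ satisfy
\begin{equation}\label{orth}
\|\phi_j\|_p\to0,\qquad \int_{S^n}\chi_j\ip{\phi_j}{\varphi}=0\quad\text{for all }\varphi\in T_\kappa\cM .
\end{equation}
Put $b_j=e^{H_j}$. By Lemma \ref{normal}(3), $(b_j-1)/\tau_j\to H$ in $W^{1,p'}$. By \eqref{Db} and Lemma \ref{normal}(1), $\cE'(\Psi_j)/\tau_j$ converges in $L^{p'}$ to
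\[
\sum_ie_i\cdot\nabla_{He_i}\kappa+\tfrac12(\dv H)\cdot\kappa=\tfrac12(\tr H)\kappa+\tfrac12(\dv H)\cdot\kappa=0 .
\]
Thus
\begin{equation}\label{res}
\|\cE'(\Psi_j)\|_{p'}=o(\tau_j).
\end{equation}
Since $\tr H_j=0$, we have $\frac1n\tr b_j=1+(1+o(1))\frac1{2n}|H_j|^2$ uniformly. The gradient of $\chi_j$ does not contribute to $\ip{D\Psi_j}{\Psi_j}$. So Lemma \ref{operator} gives
\begin{equation}\label{up}
\cE(\Psi_j)=\frac{S_n}{2n}+\frac{\tau_j^2}{4n}\int_{S^n}|H|^2|\kappa|^p+o(\tau_j^2).
\end{equation}

It remains to compare $\psi_j$ with $\Psi_j$. We have
\begin{equation}\label{phieq}
D\phi_j=\cN'(\Psi_j)\phi_j+O(|\phi_j|^{p-1})-\cE'(\Psi_j)\quad\text{on }N_j .
\end{equation}
We claim that $\|\phi_j\|_p\le C\|\cE'(\Psi_j)\|_{p'}$. If not, then along a subsequence $\hat\phi_j=\phi_j/\|\phi_j\|_p$ satisfies
\[
\|D\hat\phi_j-\cN'(\Psi_j)\hat\phi_j\|_{p'}\to0 .
\]
By local elliptic estimates, $\hat\phi_j$ converges weakly in $W^{1,p'}_{\rm loc}(S^n\setminus\Gamma)$ to some $\hat\phi\in L^p(S^n)$. The limit solves $D\hat\phi=\cN'(\kappa)\hat\phi$ off $\Gamma$, hence on $S^n$. By (B2) and \eqref{orth}, $\hat\phi=0$.

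By Rellich's theorem and the $L^p$ bound, $\hat\phi_j\to0$ in $L^{p'}(\Omega_j,g_j)$. The coefficient $\cN'(\Psi_j)$ is bounded on $(\Omega_j,g_j)$ and vanishes elsewhere. Hence $\|D\hat\phi_j\|_{p'}\to0$. This contradicts Lemma \ref{sob} and proves the claim.

By the claim, \eqref{res} and \eqref{phieq}, we have $\|\phi_j\|_p+\|D\phi_j\|_{p'}=o(\tau_j)$. Taylor's formula and \eqref{res} now give $\cE(\psi_j)=\cE(\Psi_j)+o(\tau_j^2)$. Since $\cE(\psi_j)=\frac1{2n}\int|\psi_j|^p$ and $H\neq0$, \eqref{up} contradicts \eqref{below}. This proves the first assertion.

If \eqref{Aubin} were strict on $N$, Ammann's theorem would give a nonzero solution with $\int|\phi|^p<S_n$. So equality holds. Finally, by \cite{Am}, $\lambda_{\min}^+$ is the infimum of $\|D\phi\|_{p'}^2/\int\ip{D\phi}\phi$ over the spinors for which the denominator is positive. Suppose that a smooth metric attained the infimum in \eqref{Aubin}. By H\"older's inequality, a first eigenspinor of that metric would minimize this quotient. As $D$ is invertible, a multiple of it would solve \eqref{SY} with $\int|\phi|^p=S_n$. We have just excluded this.
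\end{proof}

\end{document}
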